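\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bq}{\mathbf q}

\begin{document}

\title{Linear extension operators for $W^{m,1}$- and $BV$-extension domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $W^{1,1}$-extension domain in $\R^n$, bounded or not, has a linear extension operator which is also a strong $BV$-extension operator. Linear extension operators exist as well for all $W^{m,1}$-extension domains, and for the restrictions of $BV(\R^n)$ to an arbitrary measurable set. The last statement fails for $W^{1,1}$, even for a planar domain with the measure density condition.
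\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$, $m\ge 1$ and $1\le p<\infty$. On the Sobolev space of a domain $\Omega\subset\R^n$ we use the norm
\[
\|u\|_{W^{m,p}(\Omega)}=\sum_{j=0}^m\|\nabla^ju\|_{L^p(\Omega)}.
\]
The domain is a \emph{$W^{m,p}$-extension domain} with constant $C_0$ if each $u\in W^{m,p}(\Omega)$ is the restriction of a function $v$ with $\|v\|_{W^{m,p}(\R^n)}\le C_0\|u\|_{W^{m,p}(\Omega)}$. Nothing is assumed about how $v$ depends on $u$.

When $p>1$, the dependence can always be made linear. This was proved by Haj{\l}asz, Koskela and Tuominen \cite{HKT}; see also Shvartsman \cite{S}. Their argument relies on the maximal function and leaves the case $p=1$ open. For $p=1$, linear operators are known for particular classes of sets. These include Lipschitz domains \cite{St}, uniform domains \cite{J} and, for $m=1$, bounded simply connected planar extension domains \cite{KRZ}. Recently Garc\'ia-Bravo and Rajala \cite{GR2} added the fat Sierpi\'nski carpets that support a $(1,1)$-Poincar\'e inequality. In this paper we settle the case $p=1$ for all domains and all $m$.

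For $m=1$ the problem is tied to the space $BV(\Omega)$, normed by $\|u\|_{L^1(\Omega)}+\|Du\|(\Omega)$, and to the perimeter $P(E,\cdot)=\|D\chi_E\|$. We need the following two notions.

\begin{definition}[Strong $BV$-extension domain]
A \emph{strong extension} of $u\in BV(\Omega)$ is a function $v\in BV(\R^n)$ with $v|_\Omega=u$ and $\|Dv\|(\partial\Omega)=0$. If each $u\in BV(\Omega)$ has one with $\|v\|_{BV(\R^n)}\le C_0\|u\|_{BV(\Omega)}$, then $\Omega$ is a \emph{strong $BV$-extension domain} with constant $C_0$.
\end{definition}

\begin{definition}[Strong extension property for sets of finite perimeter]\label{def:per}
The domain $\Omega$ has this property with constant $C_0$ if each $\chi_E\in BV(\Omega)$, $E\subset\Omega$, has a strong extension of the form $\chi_{\widetilde E}$ with
\[
|\widetilde E|+P(\widetilde E,\R^n)\le C_0\big(|E|+P(E,\Omega)\big).
\]
\end{definition}

Garc\'ia-Bravo and Rajala \cite[Theorem 1.3]{GR} proved that for bounded domains both notions are equivalent to the $W^{1,1}$-extension property, and they recorded linearity as an open problem. Their version of Definition \ref{def:per} has no volume terms. The version above is that of Caputo, Koivu and Rajala \cite{CKR}, who carried the equivalence over to metric measure spaces. Our first main result adds linearity to the list.

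\begin{theorem}\label{thm:main}
For any domain $\Omega\subset\R^n$, bounded or not, the following are equivalent:
\begin{enumerate}
\item $\Omega$ is a $W^{1,1}$-extension domain.
\item $\Omega$ is a strong $BV$-extension domain.
\item $\Omega$ has the strong extension property for sets of finite perimeter.
\item There is a bounded linear operator $T\colon BV(\Omega)\to BV(\R^n)$ such that $Tu$ is always a strong extension of $u$, and $T(W^{1,1}(\Omega))\subset W^{1,1}(\R^n)$.
\end{enumerate}
The best constants in (1)--(3) and the infimum of the norms in (4) are comparable, with factors depending only on $n$.
\end{theorem}

Our second main result covers derivatives of every order.

\begin{theorem}\label{thm:higher}
Let $m\ge1$ and let $\Omega\subset\R^n$ be a $W^{m,1}$-extension domain. Then there is a bounded linear extension operator $W^{m,1}(\Omega)\to W^{m,1}(\R^n)$.
\end{theorem}

Together with \cite{HKT} and the open mapping theorem, this shows that for all $m\ge1$ and $1\le p<\infty$ the restriction $W^{m,p}(\R^n)\to W^{m,p}(\Omega)$ has a bounded linear right inverse as soon as it is onto. For $BV$-functions no hypothesis on the set is needed.

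\begin{theorem}\label{thm:BV}
Let $F\subset\R^n$ be measurable. There is a linear map $T_F\colon\{v|_F:v\in BV(\R^n)\}\to BV(\R^n)$ such that $T_Fu=u$ almost everywhere on $F$ and
\[
\|T_F(v|_F)\|_{BV(\R^n)}\le C(n)\|v\|_{BV(\R^n)}\qquad\text{for all }v\in BV(\R^n).
\]
In particular, every $BV$-extension domain has a bounded linear extension operator.
\end{theorem}

For $p>1$, the restrictions of $W^{m,p}(\R^n)$ to any domain with the measure density condition can be extended linearly \cite{HKT,S}. Example \ref{ex} shows that this is false for $W^{1,1}$. So Theorem \ref{thm:BV} has no analogue for $W^{1,1}$, and Theorem \ref{thm:main} cannot be obtained from measure density alone.

The proofs begin on the lattice $\Z^n$. In Section \ref{sec:BV} we cut an arbitrary finite set into pieces with a uniform trace inequality, and we use a maximal flow to define the extension on each piece. This scheme is borrowed from the well-linked decompositions of network routing \cite{Ra,Ch,RST}, where logarithmic factors are lost. The point here is that on $\Z^n$ only a dimensional constant is lost. In Section \ref{sec:W11} we pass from $BV$ to $W^{1,1}$, and in Section \ref{sec:higher} we reduce the higher order problem to a weighted first order one. Section \ref{sec:example} contains the example.

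\section{Preliminaries}

The letters $C$ and $c$ stand for positive constants whose value may change from line to line. Unless we say otherwise, they depend only on $n$ and $m$. Cubes are closed, $\ell(Q)$ and $x_Q$ are the side-length and the centre of $Q$, and $\lambda Q$ is the concentric dilate. The mean of $v$ over $F$ is $v_F$. For the Poincar\'e and Sobolev inequalities, compactness and the coarea formula in $BV$ we refer to \cite{AFP}.

\subsection{Polynomials and Whitney families}

Let $\cP$ be the space of polynomials of degree at most $m-1$, and put
\[
|f|_Q=\ell(Q)^{n-m}\sup_Q|f|.
\]
Let $F\subset Q$ be measurable with $|F|\ge\delta|Q|$. Since nonzero polynomials vanish only on null sets, scaling and compactness give
\begin{equation}\label{eq:remez}
\sup_Q|q|\le \frac{C}{|Q|}\int_F|q|\qquad(q\in\cP).
\end{equation}
Hence the orthogonal projection $\Pi_F$ of $L^2(F)$ onto $\cP$ extends to $L^1(F)$, with $\sup_Q|\Pi_Fv|\le C|Q|^{-1}\int_F|v|$. As $\Pi_F$ fixes $\cP$, the Poincar\'e inequality yields
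\begin{equation}\label{eq:poincare}
\sum_{j=0}^m\ell(Q)^{j-m}\|\nabla^j(v-\Pi_Fv)\|_{L^r(Q)}\le C\|\nabla^mv\|_{L^r(Q)},\qquad r\in\{1,\infty\}.
\end{equation}
These constants depend also on $\delta$. If $m=1$, then $\Pi_Fv=v_F$, and the case $r=1$ holds for $BV$-functions too.

A \emph{Whitney family} of an open set $A$ is a locally finite tiling $\cW$ of $A$ by dyadic cubes such that $\ell(Q)\le1$, $3Q\subset A$, and $\ell(Q)\le2\ell(Q')$ whenever $Q\cap Q'\neq\emptyset$. In the last situation we write $Q\sim Q'$; in particular $Q\sim Q$. If a dyadic cube $Q'$ meets $Q$ and $\ell(Q')\le\ell(Q)/4$, then its parent $\widehat Q'$ satisfies $3\widehat Q'\subset3Q$. This shows that the families of maximal cubes used below are Whitney families.

With $\cW$ comes a smooth partition of unity $\{\psi_Q\}$ on $A$ such that $\psi_Q$ is supported in $\frac98Q$, equals $1$ on $\frac12Q$, and satisfies $|\nabla^j\psi_Q|\le C_j\ell(Q)^{-j}$. Two supports meet only if $Q\sim Q'$. For a family $\bq=(q_Q)_{Q\in\cW}$ in $\cP$ let
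\[
\cE(\bq)=\sum_{Q\sim Q'}|q_Q-q_{Q'}|_Q .
\]
We have the standard estimates
\begin{equation}\label{eq:energy}
\Big\|\nabla^m\sum_Q\psi_Qq_Q\Big\|_{L^1(A)}\le C\cE(\bq),\qquad
\cE\big((\Pi_Qv)_Q\big)\le C\|\nabla^mv\|_{L^1(A)}.
\end{equation}
For the first, subtract $q_Q$ on each $Q$. For the second, use \eqref{eq:poincare} on $\frac98Q$ and $\frac98Q'$, and \eqref{eq:remez} on their intersection. If $m=1$, the second estimate holds for $v\in L^1_{\rm loc}(A)$ with $\|Dv\|(A)$ on the right.

\subsection{Measure density condition}

We use the following result from \cite{HKT}.

\begin{theorem}\label{thm:density}
If $\Omega$ is a $W^{m,p}$-extension domain for some $m\ge1$ and $1\le p<\infty$, then there is $c_\Omega>0$ such that $|\Omega\cap B(x,r)|\ge c_\Omega r^n$ for all $x\in\overline\Omega$ and $0<r\le1$.
\end{theorem}

For such a domain $|\partial\Omega|=0$ by the Lebesgue density theorem. Moreover,
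\begin{equation}\label{eq:density}
|\Omega\cap9Q|\ge c_\Omega|Q|\qquad\text{if }\ell(Q)\le1\text{ and }7Q\cap\overline\Omega\ne\emptyset.
\end{equation}

\section{Linear extension of $BV$-functions}\label{sec:BV}

In this section we prove Theorem \ref{thm:BV}, in a weighted form that is needed in Section \ref{sec:higher}.

\subsection{Decomposition of lattice sets}

Join two points of $\Z^n$ by an edge if their distance is $1$, and let $e(A,B)$ be the number of edges between disjoint sets $A$ and $B$. Fix a weight $\omega\colon\Z^n\to[0,1]$. For a finite set $A$ define a measure $\mu_A$ on $A$ and a weighted perimeter by
\[
\mu_A(\{x\})=\omega(x)+e(\{x\},\Z^n\setminus A),\qquad P_\omega(A)=\mu_A(A).
\]
For disjoint finite sets,
\begin{equation}\label{eq:split}
P_\omega(A)+P_\omega(B)=P_\omega(A\cup B)+2e(A,B).
\end{equation}
Put $\alpha=1-1/n$. By the Loomis--Whitney inequality, the projection of $A$ to some coordinate hyperplane has at least $(\#A)^\alpha$ points. Therefore
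\begin{equation}\label{eq:iso}
P_\omega(A)\ge2(\#A)^\alpha.
\end{equation}
We call $A$ \emph{$\Lambda$-linked} if
\[
\mu_A(E)\le\Lambda\, e(E,A\setminus E)\qquad\text{whenever }E\subset A\text{ and }\#E\le\tfrac12\#A.
\]

\begin{lemma}\label{lem:decomposition}
There is $\Lambda=\Lambda(n)$ such that every finite $F\subset\Z^n$ has a partition into $\Lambda$-linked sets $A_i$ with $\sum_iP_\omega(A_i)\le4P_\omega(F)$.
\end{lemma}

\begin{proof}
A \emph{block} of side $\ell\in\{1,2,4,\dots\}$ is a set $B=\ell z+\{0,\dots,\ell-1\}^n$ with $z\in\Z^n$. Exactly $2n\ell^{n-1}$ edges leave it. Call a set $A$ \emph{regular} if $P_\omega(A\cap B)\le16n\ell^{n-1}$ for all $\ell$ and all blocks $B$ of side $\ell$.

\emph{Step 1: $F$ has a partition into regular sets of total perimeter at most $2P_\omega(F)$.}
If $F$ is not regular, take a block $B$ of least side $\ell$ with $P_\omega(F\cap B)>8n\ell^{n-1}$, and let $A=F\cap B$. A point has perimeter at most $2n+1$, so $\ell\ge2$. Splitting $B$ into $2^n$ blocks gives $P_\omega(A)\le16n\ell^{n-1}$. By the minimality of $\ell$, the set $A$ is therefore regular. By \eqref{eq:split},
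\[
P_\omega(A)+P_\omega(F\setminus A)\le P_\omega(F)+4n\ell^{n-1}\le P_\omega(F)+\tfrac12P_\omega(A).
\]
Thus $P_\omega(A)+2P_\omega(F\setminus A)\le2P_\omega(F)$, and Step 1 follows by induction on $\#F$.

It remains to prove the lemma for regular $F$, with $2$ in place of $4$.

\emph{Step 2: a minimal partition.}
Let $\Phi(A)=P_\omega(A)-(\#A)^\alpha$. By \eqref{eq:iso}, $\frac12P_\omega\le\Phi\le P_\omega$. Choose a partition $\{A_i\}$ of $F$ that minimizes $\sum_i\Phi(A_i)$. Then $\sum_iP_\omega(A_i)\le2P_\omega(F)$. Fix one of its members $A$.

If $E\subset A$ and $\#E\le\frac12\#A$, splitting $A$ into $E$ and $A\setminus E$ does not decrease the sum. By the concavity of $t^\alpha$,
\begin{equation}\label{eq:reliso}
2e(E,A\setminus E)\ge(\#E)^\alpha+(\#A-\#E)^\alpha-(\#A)^\alpha\ge\tfrac1n(\#E)^\alpha.
\end{equation}
Next let $B$ be a block of side $\ell$. By \eqref{eq:split} and the subadditivity of $t^\alpha$,
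\[
\sum_i\big(\Phi(A_i\cap B)+\Phi(A_i\setminus B)\big)\le\sum_i\Phi(A_i)+4n\ell^{n-1}.
\]
By minimality, $\sum_i\Phi(A_i)\le\Phi(F\cap B)+\sum_i\Phi(A_i\setminus B)$. Since $F$ is regular, we obtain
\begin{equation}\label{eq:upper}
\mu_A(A\cap B)\le P_\omega(A\cap B)\le2\sum_i\Phi(A_i\cap B)\le40n\ell^{n-1}.
\end{equation}

\emph{Step 3: $A$ is $\Lambda$-linked.}
We use a boxing argument of the kind found in \cite{MZ}. Let $E\subset A$ with $\#E\le\frac12\#A$, and define the measure $\nu(D)=e(E\cap D,A\setminus E)$. Fix $x\in E$, and for $r\in\N$ write $D(x,r)=\{y:|y-x|_\infty<r\}$ and $E_r=E\cap D(x,r)$. Put $\gamma=(n2^{n+2})^{-n}$, and let $r$ be the largest number in $\{1,2,4,\dots\}$ with $\#E_r\ge\gamma r^n$.

An edge from $E_s$ to $E\setminus E_s$ ends in $E_{s+1}\setminus E_s$ and is determined by that endpoint. So for some integer $s\in[r,2r)$ we have $e(E_s,E\setminus E_s)\le\#E_{2r}/r\le2^n\gamma r^{n-1}$. Applying \eqref{eq:reliso} to $E_s$ gives
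\[
\gamma^\alpha r^{n-1}\le2n\big(\nu(D(x,2r))+2^n\gamma r^{n-1}\big)=2n\,\nu(D(x,2r))+\tfrac12\gamma^\alpha r^{n-1}.
\]
Thus every $x\in E$ has a radius $r$ with $r^{n-1}\le C\nu(D(x,2r))$. By the Vitali covering lemma there are disjoint sets $D(x_j,2r_j)$ of this kind such that the sets $D(x_j,6r_j)$ cover $E$. Each of the latter is covered by $C$ blocks of side $r_j$. By \eqref{eq:upper},
\[
\mu_A(E)\le C\sum_jr_j^{n-1}\le C\nu(\Z^n)=Ce(E,A\setminus E).\qedhere
\]
\end{proof}

\subsection{Linear almost minimizers}

\begin{proposition}\label{prop:lattice}
Let $U\subset\Z^n$ be finite and $\omega\colon\Z^n\to[0,1]$. For functions $v$ and $f$ that vanish outside $U$, let
\[
\mathcal G(v,f)=\sum_{\text{edges }xy}|v(x)-v(y)|+\sum_{x\in U}\omega(x)|v(x)-f(x)|.
\]
There is a linear map $L$ on these functions such that $\mathcal G(Lf,f)\le C(n)\,\mathcal G(v,f)$ for all $v$ and $f$.
\end{proposition}

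\begin{proof}
Among the partitions of $U$ into $\Lambda$-linked sets choose one, $\{A_i\}$, that minimizes $\sum_iP_\omega(A_i)$. Any union of its members can be repartitioned by Lemma \ref{lem:decomposition}. Hence, for every set $J$ of indices,
\begin{equation}\label{eq:cut}
\sum_{i\in J}P_\omega(A_i)\le4P_\omega\Big(\bigcup_{i\in J}A_i\Big).
\end{equation}

Form a network whose vertices are the indices $i$, a terminal $t_x$ for each $x\in U$, and one more terminal $t_\infty$. Join $i$ to $j\ne i$ with capacity $e(A_i,A_j)$, to $t_x$ for $x\in A_i$ with capacity $\omega(x)$, and to $t_\infty$ with capacity $e(A_i,\Z^n\setminus U)$. The total capacity leaving $J$ is $P_\omega(\bigcup_{i\in J}A_i)$. By \eqref{eq:cut} and the max-flow min-cut theorem, there is a flow in which each $i$ sends the amount $P_\omega(A_i)$ to the terminals and each edge carries at most four times its capacity. Decompose this flow into weighted simple paths, each running from an index to a terminal.

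Give $t_x$ the value $f(x)$ and $t_\infty$ the value $0$. Let $d_i$ be the weighted average of the terminal values of the paths that start at $i$. Set $Lf=d_i$ on $A_i$ and $Lf=0$ outside $U$. The paths do not depend on $f$, so $L$ is linear.

Given $v$, let $c_i$ be a median of $v$ on $A_i$ for the counting measure, and let $\bar v=\sum_ic_i\chi_{A_i}$. Apply the definition of a linked set to $A_i\cap\{v>t\}$ for $t>c_i$ and to $A_i\cap\{v<t\}$ for $t<c_i$, and integrate in $t$. This gives
\[
\mathcal G(\bar v,f)\le\mathcal G(v,f)+\sum_i\int_{A_i}|v-c_i|\,d\mu_{A_i}\le(1+\Lambda)\mathcal G(v,f).
\]
Give the vertex $i$ the value $c_i$. Then $\mathcal G(\bar v,f)$ is the sum, over the edges of the network, of the capacity times the absolute difference of the end values. The triangle inequality along the paths therefore yields $\sum_iP_\omega(A_i)|d_i-c_i|\le4\mathcal G(\bar v,f)$. Consequently,
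\[
\mathcal G(Lf,f)\le\mathcal G(\bar v,f)+\sum_iP_\omega(A_i)|d_i-c_i|\le5(1+\Lambda)\mathcal G(v,f).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:weighted}
Let $\omega\colon\R^n\to[0,\infty]$ be measurable and, with the convention $\infty\cdot0=0$, let
\[
\cF(v,f)=\|Dv\|(\R^n)+\int_{\R^n}\omega|v-f|.
\]
Let $V_\omega$ be the vector space of measurable $f$ such that $\cF(v,f)<\infty$ for some $v\in BV(\R^n)$. There is a linear map $L\colon V_\omega\to L^1_{\rm loc}(\R^n)$ such that
\[
\cF(Lf,f)\le C(n)\,\cF(v,f)\qquad\text{for all }f\in V_\omega,\ v\in BV(\R^n).
\]
\end{theorem}

\begin{proof}
Let $\omega_k=\min(\omega,k)\chi_{[-k,k]^n}$, and let $\cF_k$ be the corresponding functional. Identify $\Z^n$ with the grid of cubes of side $1/k$, and let $U$ consist of the cubes in $[-k-1,k+1]^n$. Give a cube $Q$ the weight $k^{n-1}\int_Q\omega_k\le1$. For functions that are constant on the cubes and vanish outside $U$, we have $\cF_k=k^{1-n}\mathcal G$.

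For $f\in V_\omega$ the function $\omega_kf$ is integrable. Let $f_k$ be equal on each cube to the $\omega_k$-weighted mean of $f$, or to $0$ if the cube has weight zero. Let $L_kf$ be the image of $f_k$ under the map of Proposition \ref{prop:lattice}.

Take a $1$-Lipschitz cutoff $0\le\eta_k\le1$ that equals $1$ on $[-k,k]^n$ and $0$ outside $[-k-1,k+1]^n$. Given $v\in BV(\R^n)$, let $v_k=\sum_Q(\eta_kv)_Q\chi_Q$. The Poincar\'e inequality gives
\[
\|Dv_k\|(\R^n)\le C\|Dv\|(\R^n)+o(1),\qquad \int\omega_k|v_k-v|\le C\|Dv\|(\R^n).
\]
Also $\int\omega_k|v_k-f_k|\le\int\omega_k|v_k-f|$, and hence $\int\omega_k|f_k-f|\le2\int\omega_k|v_k-f|$. Therefore
\begin{equation}\label{eq:Lk}
\cF_k(L_kf,f)\le C\cF_k(v_k,f_k)+\int\omega_k|f_k-f|\le C\cF(v,f)+o(1).
\end{equation}

The functions $L_kf$ have compact support, so by the Sobolev inequality they are bounded in $L^{n/(n-1)}$. By \eqref{eq:Lk} they form a precompact subset of $L^1_{\rm loc}$. Fix a free ultrafilter on $\N$ and let $Lf$ be their limit along it. Then $L$ is linear. Since $\cF_j\le\cF_k$ for $j\le k$, lower semicontinuity gives $\cF_j(Lf,f)\le C\cF(v,f)$. It remains to let $j\to\infty$.
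\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
Take $\omega=\infty$ on $F$ and $\omega=1$ elsewhere. Put $T_Fu=Lf$, where $f$ is the zero extension of $u$. If $u=v|_F$, then $\cF(v,f)\le\|v\|_{BV(\R^n)}$. The bound for $\cF(Lf,f)$ shows that $Lf=u$ almost everywhere on $F$, and it controls $\|DLf\|(\R^n)+\|Lf\|_{L^1(\R^n\setminus F)}$.
\end{proof}

\section{Equivalence of linear and nonlinear $W^{1,1}$-extendability}\label{sec:W11}

An extension given by Theorem \ref{thm:BV} may jump across $\partial\Omega$. General $L^1$ jumps cannot be removed linearly, since the trace map $W^{1,1}(\R^n_+)\to L^1(\R^{n-1})$ has no bounded linear right inverse \cite{P}. We will instead smooth the function inside $\Omega$, write the result as an absolutely convergent series, and extend each term at its own scale. The first two subsections apply to every $m\ge1$.

\subsection{Whitney smoothing operator}

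We use a variant of the operator from \cite[Section 3]{GR}. For an open set $A$ take the Whitney family of maximal dyadic cubes with $\ell(Q)\le1$ and $3Q\subset A$, and put
\[
S_Au=\sum_Q\psi_Q\Pi_Qu,\qquad Z_Au=\sum_Q\psi_Q(u-\Pi_Qu).
\]
Thus $S_Au\in C^\infty(A)$, and $Z_Au$ is the zero extension of $u-S_Au$ to $\R^n$.

\begin{lemma}\label{lem:smoothing}
The operators $Z_A\colon W^{m,1}(A)\to W^{m,1}(\R^n)$ and $S_A\colon W^{m,1}(A)\to W^{m,1}(A)$ have norm at most $C$. If $m=1$, the same holds for $Z_A\colon BV(A)\to BV(\R^n)$ and $S_A\colon BV(A)\to W^{1,1}(A)$, and $\|DZ_Au\|(\R^n\setminus A)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:poincare}, the function $\psi_Q(u-\Pi_Qu)$ has norm at most $C\|\nabla^mu\|_{L^1(\frac98Q)}$, or $C\|Du\|(\frac98Q)$ in the $BV$ case. So the series for $Z_Au$ converges absolutely, and its terms have compact support in $A$. All the claims follow.
\end{proof}

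\subsection{From approximate to exact extensions}

Let $\Omega$ be a $W^{m,1}$-extension domain, let $X=W^{m,1}(\Omega)$, and let $R\colon W^{m,1}(\R^n)\to X$ be the restriction. In this subsection $\|\cdot\|$ denotes $W^{m,1}$-norms. Let $\mathcal D_k$ be the set of dyadic cubes of side $2^{-k}$ with $7Q\cap\overline\Omega\neq\emptyset$. A linear operator $T_k\colon X\to W^{m,1}(\R^n)$ is an \emph{approximate extension at scale $2^{-k}$} if
\begin{equation}\label{eq:approx}
T_ku=\sum_{Q\in\mathcal D_k}\varphi_Q\,\Pi_{\Omega\cap9Q}u\qquad\text{in }\Omega.
\end{equation}
Here the $\varphi_Q$ are smooth functions, independent of $u$ and supported in $3Q$, with $\sum_Q\varphi_Q=1$ in $\Omega$ and $|\nabla^j\varphi_Q|\le C2^{jk}$ for $j\le m$.

\begin{proposition}\label{prop:exact}
Suppose that $T_k$, $k\geq1$, are approximate extensions at scales $2^{-k}$ with $\sup_k\|T_k\|<\infty$. Let $M\ge1$ be such that $\limsup_k\|T_ku\|\le M\|u\|$ for every $u\in X$. Then there is a linear extension operator $X\to W^{m,1}(\R^n)$ of norm at most $CM$.
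\end{proposition}

\begin{proof}
\emph{Step 1: strong convergence.}
Write $R_k=RT_k$. By \eqref{eq:density}, each $R_k$ is bounded from the $L^1(\Omega)$-norm to $X$. Let $u\in C_c^\infty(\R^n)|_\Omega$. By \eqref{eq:poincare} with $r=\infty$, we have $|\nabla^j(R_ku-u)|\le C(u,\Omega)2^{-k(m-j)}$ for $j\le m$, and the supports stay in a fixed ball. Hence $R_ku\to u$ weakly in $X$.

Such functions are dense in $X$, because $R$ is onto. Take a dense sequence $u_1,u_2,\dots$ of them. By Mazur's lemma in $X^k$, we may replace $T_k$ by a finite convex combination of the $T_j$, $j\ge k$, so that $\|R_ku_i-u_i\|\le1/k$ for $i\le k$. All the bounds above persist, and now $R_ku\to u$ in $X$ for every $u$. We no longer need \eqref{eq:approx}.

\emph{Step 2: a localization estimate.}
Steps 2 and 3 form a gliding hump argument, in the spirit of \cite{JZ}. Let $\cK\subset X$ be bounded in $X$ and compact in $W^{m,1}_{\rm loc}(\Omega)$, and suppose that its elements vanish outside a fixed ball. We give $\cK$ the topology of $W^{m,1}_{\rm loc}(\Omega)$. By the extension property and Rellich's theorem, convergence in $\cK$ implies convergence in $L^1(\Omega)$. So each $R_k\colon\cK\to X$ is continuous.

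Put $\cJ w=(w,\nabla w,\dots,\nabla^mw)$, so that $\|w\|=\|\cJ w\|_{L^1}$, and put $\|w\|_F=\|\chi_F\cJ w\|_{L^1}$. Let $b=1+\sup_k\|R_k\|$. We claim that for every compact $K\subset\Omega$, every $\eta>0$ and all large $k$, there is a compact $K'$ with $K\subset K'\subset\Omega$ such that
\begin{equation}\label{eq:hump}
\|\cJ R_kw-\chi_K\cJ w\|_{L^1}<(2b+1)\|w\|_{K'\setminus K}+\eta\qquad\text{for all }w\in\cK.
\end{equation}
Indeed, let $k_i\to\infty$ and $w_i\to w$ in $\cK$. Then $\|w_i-w\|_K\to0$, and $\|w\|_{\Omega\setminus K}\le\|w_i\|_{\Omega\setminus K}+o(1)$ by Fatou's lemma. Thus
\[
\|w_i-R_{k_i}w_i\|\le\|w-R_{k_i}w\|+b\|w_i-w\|\le2b\|w_i\|_{\Omega\setminus K}+o(1).
\]
Since $\cK$ is compact, this proves \eqref{eq:hump} for all large $k$ with $\Omega$ in place of $K'$. Fix such a $k$. The set of those $w$ that satisfy the inequality for a given compact $K'$ is open in $\cK$. These sets increase with $K'$ and cover $\cK$, so one of them equals $\cK$. This proves the claim.

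\emph{Step 3: extension on $\cK$.}
Given $\varepsilon>0$, we construct a linear map $A\colon\operatorname{span}\cK\to W^{m,1}(\R^n)$ with
\begin{equation}\label{eq:A}
\|Aw\|\le M\|w\|+\varepsilon,\qquad\|RAw-w\|\le\varepsilon\qquad\text{for all }w\in\cK.
\end{equation}
Iterating \eqref{eq:hump} with $\eta=2^{-j}$, we find $K_1\subset K_2\subset\cdots$ and $k_1<k_2<\cdots$ such that
\[
\sum_j\|\cJ R_{k_j}w-\chi_{K_j}\cJ w\|_{L^1}\le(2b+1)\|w\|+1\le C_{\cK}\qquad(w\in\cK).
\]
Fix $N\in\N$. Let $U_i$ be the average of the $R_{k_j}$, and $\phi_i$ the average of the $\chi_{K_j}$, over $(i-1)N<j\le iN$. Let $U_0=0$ and $\phi_0=0$. The functions $\Delta_iw=(U_i-U_{i-1})w$ sum to $w$. Since $0=\phi_0\le\phi_1\le\dots\le1$, we have
\[
\sum_i\|\Delta_iw\|\le\|w\|+2C_{\cK}/N.
\]
Choose $N$ so that $2MC_{\cK}/N\le\varepsilon/2$. Each set $\Delta_i\cK$ is compact in $X$, and the $T_k$ are uniformly bounded. So there is $l_i$ such that, for all $z\in\Delta_i\cK$,
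\[
\|T_{l_i}z\|\le M\|z\|+2^{-i-1}\varepsilon,\qquad\|R_{l_i}z-z\|\le2^{-i}\varepsilon.
\]
Then $Aw=\sum_iT_{l_i}\Delta_iw$ converges absolutely on $\operatorname{span}\cK$ and satisfies \eqref{eq:A}.

\emph{Step 4: conclusion.}
Let $\{\zeta_\nu\}_{\nu\ge1}$ be a partition of unity on $\R^n$ by the integer translates of one function in $C_c^\infty(\R^n)$. Let $\cK_\nu$ be the closure of $\{\zeta_\nu S_\Omega u:\|u\|\le1\}$ in $W^{m,1}_{\rm loc}(\Omega)$. The derivatives of any given order of these functions are locally uniformly bounded in $\Omega$. So $\cK_\nu$ is compact, and it is bounded in $X$ by Fatou's lemma. Let $A_\nu$ be given by Step 3 with $\varepsilon=2^{-\nu-1}$, and set
\[
\widetilde Tu=Z_\Omega u+\sum_\nu A_\nu(\zeta_\nu S_\Omega u).
\]
This operator is linear. Since $\sum_\nu\|\zeta_\nu S_\Omega u\|\le C\|u\|$, the estimates \eqref{eq:A} give $\|\widetilde T\|\le CM$ and $\|R\widetilde T-\mathrm{Id}\|\le\frac12$. The required operator is $\widetilde T(R\widetilde T)^{-1}$.
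\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Now $m=1$. We prove the implications
\[
(1)\Longrightarrow(4)\Longrightarrow(2)\Longrightarrow(3)\Longrightarrow(1),
\]
of which the second is trivial. For bounded domains the last two are contained in \cite{GR,CKR}. We include short proofs in order to cover all domains and to follow the constants. In each implication $C_0\ge1$ is the constant of the hypothesis.

\begin{proof}[Proof of the implication (1) $\Longrightarrow$ (4)]
Let $F_k=\bigcup_{Q\in\mathcal D_k}Q$, and let $\rho_k$ be a standard mollifier supported in $B(0,2^{-k})$. For $u\in W^{1,1}(\Omega)$ define
\[
u_k=\sum_{Q\in\mathcal D_k}u_{\Omega\cap9Q}\chi_Q\quad\text{on }F_k,\qquad T_ku=\rho_k*T_{F_k}u_k,
\]
where $T_{F_k}$ comes from Theorem \ref{thm:BV}.

To see that this makes sense, take an extension $v$ of $u$ with $\|v\|_{W^{1,1}(\R^n)}\le C_0\|u\|_{W^{1,1}(\Omega)}$. Let $w_k=u_k$ on $F_k$, and $w_k=v_Q$ on the other dyadic cubes $Q$ of side $2^{-k}$. By the Poincar\'e inequality,
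\[
\|w_k\|_{BV(\R^n)}\le C\|v\|_{W^{1,1}(\R^n)}+C\sum_{Q\in\mathcal D_k}\ell(Q)^{n-1}|v_{\Omega\cap9Q}-v_Q|.
\]
If $9Q\subset\Omega$, the corresponding term is at most $C\int_{9Q}|\nabla v|$. Otherwise $9Q$ meets $\partial\Omega$, and by \eqref{eq:density} the same bound holds with $C/c_\Omega$ in place of $C$. Hence
\[
\|T_ku\|_{W^{1,1}(\R^n)}\le C\|w_k\|_{BV(\R^n)}\le C\|v\|_{W^{1,1}(\R^n)}+\frac C{c_\Omega}\int_{\{\operatorname{dist}(\cdot,\partial\Omega)\le C2^{-k}\}}|\nabla v|.
\]
The last integral tends to zero, because $|\partial\Omega|=0$. Also, \eqref{eq:approx} holds with $\varphi_Q=\rho_k*\chi_Q$. So Proposition \ref{prop:exact} gives a linear $W^{1,1}$-extension operator $T'$ of norm at most $CC_0$.

For $u\in BV(\Omega)$ put $Tu=Z_\Omega u+T'S_\Omega u$. By Lemma \ref{lem:smoothing} and $|\partial\Omega|=0$, this operator has all the properties in (4), and $\|T\|\le CC_0$.
\end{proof}

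\begin{proof}[Proof of the implication (2) $\Longrightarrow$ (3)]
Let $v$ be a strong extension of $\chi_E$ given by (2). By the coarea formula, $\int_0^1\|\chi_{\{v>t\}}\|_{BV(\R^n)}\,dt\le\|v\|_{BV(\R^n)}$, and $P(\{v>t\},\partial\Omega)=0$ for almost every $t$. So $\widetilde E=\{v>t\}$ works for some $t\in(0,1)$.
\end{proof}

\begin{proof}[Proof of the implication (3) $\Longrightarrow$ (1)]
Let $\Omega'=\R^n\setminus\overline\Omega$. Given $\chi_E\in BV(\Omega)$, consider
\[
w=\chi_{\widetilde E}-Z_\Omega\chi_E-Z_{\Omega'}(\chi_{\widetilde E}|_{\Omega'}).
\]
By Lemma \ref{lem:smoothing}, this is a $BV$-function that is smooth outside $\partial\Omega$ and satisfies $\|Dw\|(\partial\Omega)=0$. Thus $w\in W^{1,1}(\R^n)$. It extends $S_\Omega\chi_E$, and its norm is at most $CC_0\|\chi_E\|_{BV(\Omega)}$.

Let $\xi\in W^{1,1}(\Omega)^*$ and $0\le u\in W^{1,1}(\Omega)$. The identity $S_\Omega u=\int_0^\infty S_\Omega\chi_{\{u>t\}}\,dt$ holds pointwise, also for the gradients, and $\xi$ is given by integration against bounded functions. By Fubini's theorem and the coarea formula,
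\[
|\xi(S_\Omega u)|\le CC_0\|R^*\xi\|\int_0^\infty\|\chi_{\{u>t\}}\|_{BV(\Omega)}\,dt=CC_0\|R^*\xi\|\,\|u\|_{W^{1,1}(\Omega)}.
\]
The same bound holds for $\xi(u-S_\Omega u)=(R^*\xi)(Z_\Omega u)$. Splitting a general $u$ into its positive and negative parts, we get $\|\xi\|\le CC_0\|R^*\xi\|$ for all $\xi$. By \cite[Theorem 4.13]{Ru}, the image under $R$ of the open ball of radius $CC_0$ then contains the open unit ball. This is (1).
\end{proof}

\section{Extension domains of higher order}\label{sec:higher}

In this section we prove Theorem \ref{thm:higher} for $m\ge2$. The idea is that, on a Whitney cube of the complement, the data visible from the cube determine a polynomial in $\cP$ up to one free parameter. That parameter is chosen by Theorem \ref{thm:weighted}. Describing the local freedom by seminorms on polynomials is an idea familiar from the work of Fefferman, Israel and Luli \cite{FIL} for $p>n$.

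Let $\Omega$ be a $W^{m,1}$-extension domain and fix $k\ge1$. Constants may now depend on $c_\Omega$, but never on $k$. Consider the dyadic cubes with $2^{-k}\le\ell(Q)\le1$ such that $\ell(Q)=2^{-k}$ or $3Q\cap\overline\Omega=\emptyset$. The maximal ones form a Whitney family $\cW$ of $\R^n$. Call $Q\in\cW$ \emph{small} if $\ell(Q)=2^{-k}$, \emph{large} if $\ell(Q)=1$, and \emph{free} otherwise. By maximality, $7Q$ meets $\overline\Omega$ unless $Q$ is large, so \eqref{eq:density} applies to small and free cubes. Near $\overline\Omega$, only the functions $\psi_Q$ of small cubes are nonzero. When $Q$ is understood we write $\ell=\ell(Q)$.

\subsection{Seminorms defined by rays}

For $x\notin\overline\Omega$ and $\theta\in\mathbb S^{n-1}$ let
\[
\tau=\tau(x,\theta)=\inf\{t>0:x+t\theta\in\overline\Omega\}\in(0,\infty].
\]
This function is lower semicontinuous. For a free cube $Q$ and $f\in C^\infty(\R^n)$ put
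\begin{gather*}
\Gamma_Q=\{(x,\theta):|x-x_Q|<\varepsilon\ell,\ \tau(x,\theta)\le9\sqrt n\,\ell\},\\
N_Q(f)=\sum_{j=0}^{m-2}\ell^{j-m}\int_{\Gamma_Q}|\nabla^jf(x+\tau\theta)|\,dx\,d\theta,
\end{gather*}
where $\varepsilon\in(0,\frac14)$ is fixed in the next lemma. For small and large cubes put $N_Q(f)=|f|_Q$.

\begin{lemma}\label{lem:N}
If $\varepsilon=\varepsilon(n,m,c_\Omega)$ is small enough, then for all $Q\in\cW$ and $q\in\cP$ we have $N_Q(q)\le C|q|_Q$ and
\begin{align}
|q|_Q&\le C\big(N_Q(q)+\ell^{n-m}|q(x_Q)|\big),\label{eq:N2}\\
|q|_Q&\le C\big(N_Q(q)+\ell^{n-1}|\nabla^{m-1}q|\big).\label{eq:N3}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $Q$ is free and rescale so that $\ell=1$. The first claim is clear. Let $|x-x_Q|<\varepsilon$ and $\Theta_x=\{\theta:\tau(x,\theta)\le9\sqrt n\}$. The cone $\{x+t\theta:\theta\in\Theta_x,\ 0\le t\le9\sqrt n\}$ contains $\Omega\cap9Q$, so $\Theta_x$ has measure at least $c$. For $\theta\in\Theta_x$ put $\sigma(x,\theta)=\sum_{j\le m-2}|\nabla^jq(x+\tau\theta)|$.

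Taylor's formula at $x+\tau\theta$ gives $|q|_Q\le C(\sigma(x,\theta)+|\nabla^{m-1}q|)$. Averaging over $\Gamma_Q$ proves \eqref{eq:N3}.

The polynomial $t\mapsto q(x+t\theta)$ is determined by its value at $0$ and its derivatives of order at most $m-2$ at $\tau\in[1,9\sqrt n]$. So it is bounded on $[0,9\sqrt n]$ by $C(|q(x)|+\sigma(x,\theta))$. Integrating over the cone and using \eqref{eq:remez}, we get
\[
|q|_Q\le C|q(x)|+C\int_{\Theta_x}\sigma(x,\theta)\,d\theta
\]
with $C$ independent of $\varepsilon$. Now $|q(x)|\le|q(x_Q)|+C\varepsilon|q|_Q$, and the last term can be absorbed if $\varepsilon$ is small. Averaging over $x$ proves \eqref{eq:N2}.
\end{proof}

The next lemma is a one-dimensional Hardy inequality averaged over directions. It is the reason why $N_Q$ only involves derivatives of order at most $m-2$.

\begin{lemma}\label{lem:hardy}
Let $\bq=(q_Q)_{Q\in\cW}$ be a family in $\cP$ and $w=\sum_Q\psi_Qq_Q$. Then
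\[
\sum_{Q\text{ free}}N_Q(w-q_Q)\le C\cE(\bq).
\]
\end{lemma}

\begin{proof}
Let $g=|\nabla^mw|$. If $(x,\theta)\in\Gamma_Q$, then $w=q_Q$ near $x$. For $j\le m-2$, Taylor's formula therefore gives
\[
\ell^{j-m}|\nabla^j(w-q_Q)(x+\tau\theta)|\le C\ell^{j-m}\int_0^\tau(\tau-s)^{m-1-j}g(x+s\theta)\,ds\le C\int_0^\tau\frac{\tau-s}{\tau^2}g(x+s\theta)\,ds.
\]
The sets $\Gamma_Q$ are disjoint. For fixed $\theta$ and $s$ substitute $y=x+s\theta$, and note that $\tau(x,\theta)=\tau(y,\theta)+s$. The sum in the lemma is then at most
\[
C\int_{\mathbb S^{n-1}}\int_{\{y\notin\overline\Omega\,:\,\tau(y,\theta)<\infty\}}g(y)\int_0^\infty\frac{\tau(y,\theta)}{(\tau(y,\theta)+s)^2}\,ds\,dy\,d\theta\le C\int_{\R^n}g.
\]
We conclude by \eqref{eq:energy}.
\end{proof}

We now single out the free parameter. Let $M_Q=\sum_{Q'\sim Q}N_{Q'}$. By \eqref{eq:N3}, $M_Q$ attains its minimum $\beta_Q$ on $\{q\in\cP:|\nabla^{m-1}q|=1\}$, say at $e_Q$. Testing with a homogeneous polynomial centred at $x_Q$ and using Lemma \ref{lem:N}, we see that
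\begin{equation}\label{eq:beta}
\beta_Q\le C\ell^{n-1},\qquad c\ell^{n-1}\le|e_Q|_Q\le C\ell^{n-1},\qquad\beta_Q|\nabla^{m-1}q|\le M_Q(q)\quad(q\in\cP).
\end{equation}
If $Q$ is not free, then $\beta_Q\ge|e_Q|_Q\ge c\ell^{n-1}$. Put $\xi_Q=\nabla^{m-1}e_Q$, and for a tensor $a$ of order $m-1$ define
\[
\pi_Qa=\langle a,\xi_Q\rangle e_Q\in\cP.
\]

\begin{lemma}\label{lem:pi}
For $Q\sim Q'$, $q\in\cP$ and every tensor $a$,
\begin{gather}
|q-\pi_Q\nabla^{m-1}q|_Q\le C\big(N_Q(q)+\beta_Q|\nabla^{m-1}q|\big)\le CM_Q(q),\label{eq:pi1}\\
|\pi_Qa-\pi_{Q'}a|_Q\le C(\beta_Q+\beta_{Q'})|a|.\label{eq:pi2}
\end{gather}
\end{lemma}

\begin{proof}
The map $q\mapsto q-\pi_Q\nabla^{m-1}q$ has norm at most $C$ for $|\cdot|_Q$ and annihilates $e_Q$. For \eqref{eq:pi1} it thus suffices to bound $|q-te_Q|_Q$ for some $t\in\R$. Let $c_1>0$ be a small constant. If $\beta_Q\ge c_1\ell^{n-1}$, take $t=0$ and use \eqref{eq:N3}.

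Otherwise \eqref{eq:N2} and \eqref{eq:beta} give $\ell^{n-m}|e_Q(x_Q)|\ge c\ell^{n-1}$, provided $c_1$ is small enough. Take $t=q(x_Q)/e_Q(x_Q)$, so that $|t|\le C\ell^{1-n}|q|_Q$. By \eqref{eq:N2}, and then by \eqref{eq:N3},
\[
|q-te_Q|_Q\le C\big(N_Q(q)+|t|\beta_Q\big)\le C\big(N_Q(q)+\beta_Q|\nabla^{m-1}q|\big).
\]

For \eqref{eq:pi2}, let $s=\langle\xi_Q,\xi_{Q'}\rangle$. Since $N_Q(e_{Q'})\le\beta_{Q'}$, the first inequality in \eqref{eq:pi1} gives $|e_{Q'}-se_Q|_Q\le C(\beta_Q+\beta_{Q'})$. Exchanging $Q$ and $Q'$ and taking top order derivatives, we get the same bound for $\ell^{n-1}|\xi_Q-s\xi_{Q'}|$. It remains to write
\[
\pi_{Q'}a-\pi_Qa=\langle a,\xi_{Q'}\rangle(e_{Q'}-se_Q)+\langle a,s\xi_{Q'}-\xi_Q\rangle e_Q.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:higher}}

\begin{proof}
The case $m=1$ is contained in Theorem \ref{thm:main}. For $m\geq 2$, by Proposition \ref{prop:exact} it is enough to construct an approximate extension $T_k$ whose norm is bounded independently of $k$.

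Let $u\in W^{m,1}(\Omega)$. Define smooth functions $f_Q$, linear in $u$, by
\[
f_Q=\Pi_{\Omega\cap9Q}u\ \ (Q\text{ small}),\qquad f_Q=0\ \ (Q\text{ large}),\qquad f_Q=\sum_{Q'\text{ small}}\psi_{Q'}f_{Q'}\ \ (Q\text{ free}).
\]

\emph{Step 1: a competitor.}
Let $v\in W^{m,1}(\R^n)$ be any extension of $u$. It will only be used in estimates. Put $q_Q=\Pi_Qv$ for free cubes and $q_Q=f_Q$ for the others. The cubes $9Q$ with $Q$ small have bounded overlap. Hence \eqref{eq:remez} and \eqref{eq:poincare} give $\sum_Q|q_Q-\Pi_Qv|_Q\le C\|v\|_{W^{m,1}(\R^n)}$. By \eqref{eq:energy},
\begin{equation}\label{eq:competitor}
\cE(\bq)\le C\|v\|_{W^{m,1}(\R^n)}.
\end{equation}
The function $G=\sum_Q(\nabla^{m-1}q_Q)\chi_Q$ is integrable by \eqref{eq:poincare}, and $\|DG\|(\R^n)\le C\cE(\bq)$. If $Q$ is free, then $f_Q=\sum_{Q'}\psi_{Q'}q_{Q'}$ near $\overline\Omega$. So Lemma \ref{lem:hardy} gives
\begin{equation}\label{eq:data}
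\sum_{Q\in\cW}N_Q(q_Q-f_Q)\le C\cE(\bq).
\end{equation}

\emph{Step 2: local fits.}
Every $d$-dimensional subspace of a normed space is the range of a projection of norm at most $d$. Apply this to the diagonal copy of $\cP$ in $\prod_{Q'\sim Q}C^\infty(\R^n)$, with the seminorm $\sum_{Q'\sim Q}N_{Q'}$ and modulo null vectors, and lift the result linearly to $\cP$. We obtain $\lambda_Q\in\cP$, linear in $u$, such that
\[
M_Q(q-\lambda_Q)\le C\sum_{Q'\sim Q}N_{Q'}(q-f_{Q'})\qquad\text{for all }q\in\cP.
\]
Take $q=q_Q$, and note that $N_{Q'}(q_Q-q_{Q'})\le C|q_Q-q_{Q'}|_Q$. With \eqref{eq:data} we get
\begin{equation}\label{eq:fit}
\sum_QM_Q(q_Q-\lambda_Q)\le C\cE(\bq).
\end{equation}

\emph{Step 3: the free parameters.}
Apply Theorem \ref{thm:weighted} componentwise, with
\[
\omega=\sum_Q\frac{\beta_Q}{|Q|}\chi_Q,\qquad f=\sum_Q(\nabla^{m-1}\lambda_Q)\chi_Q.
\]
The weight does not depend on $u$. By \eqref{eq:beta} and \eqref{eq:fit}, $\cF(G,f)\le C\cE(\bq)$. So $\widetilde G=Lf$ is defined, is linear in $u$, and satisfies
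\[
\|D(\widetilde G-G)\|(\R^n)+\int\omega|\widetilde G-G|\le C\cE(\bq).
\]
Let $h_Q=\widetilde G_Q-\nabla^{m-1}q_Q$ be the mean of $\widetilde G-G$ over $Q$. The first order case of \eqref{eq:energy} gives
\begin{equation}\label{eq:h}
\sum_{Q\sim Q'}\ell(Q)^{n-1}|h_Q-h_{Q'}|+\sum_Q\beta_Q|h_Q|\le C\cE(\bq).
\end{equation}
Now define
\[
\widetilde q_Q=\begin{cases}\lambda_Q+\pi_Q(\widetilde G_Q-\nabla^{m-1}\lambda_Q),&Q\text{ free},\\ f_Q,&\text{otherwise},\end{cases}
\qquad T_ku=\sum_Q\psi_Q\widetilde q_Q.
\]
The operator $T_k$ is linear and satisfies \eqref{eq:approx}.

\emph{Step 4: the norm.}
Write $\widetilde q_Q=q_Q+\pi_Qh_Q+r_Q$. If $Q$ is free, then
\[
r_Q=(\lambda_Q-q_Q)-\pi_Q\nabla^{m-1}(\lambda_Q-q_Q),
\]
and so $|r_Q|_Q\le CM_Q(\lambda_Q-q_Q)$ by \eqref{eq:pi1}. Otherwise $r_Q=-\pi_Qh_Q$ and $|r_Q|_Q\le C\beta_Q|h_Q|$. Moreover, for $Q\sim Q'$, \eqref{eq:pi2} and \eqref{eq:beta} give
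\[
|\pi_Qh_Q-\pi_{Q'}h_{Q'}|_Q\le C\big(\ell^{n-1}|h_Q-h_{Q'}|+\beta_Q|h_Q|+\beta_{Q'}|h_{Q'}|\big).
\]
By \eqref{eq:fit} and \eqref{eq:h}, it follows that $\cE(\widetilde\bq)\le C\cE(\bq)$. Hence, by \eqref{eq:energy} and \eqref{eq:competitor},
\[
\|\nabla^mT_ku\|_{L^1(\R^n)}\le C\|v\|_{W^{m,1}(\R^n)}.
\]

For the lower order terms, let $Q_0$ be a dyadic cube of side $1$. If $7Q_0\cap\overline\Omega=\emptyset$, then $Q_0$ and its neighbours are large, and $T_ku=0$ on $Q_0$. Otherwise \eqref{eq:density} and \eqref{eq:poincare} give
\[
\|T_ku\|_{W^{m,1}(Q_0)}\le C\|\nabla^mT_ku\|_{L^1(9Q_0)}+C\|T_ku\|_{L^1(\Omega\cap9Q_0)}.
\]
By \eqref{eq:approx}, $\|T_ku\|_{L^1(\Omega)}\le C\|u\|_{L^1(\Omega)}$. Summing over $Q_0$ yields $\|T_ku\|_{W^{m,1}(\R^n)}\le C\|v\|_{W^{m,1}(\R^n)}$. Since $v$ was an arbitrary extension of $u$, we have $\|T_k\|\le CC_0$.
\end{proof}

\section{Measure density is not enough}\label{sec:example}

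In the following example the obstruction of Peetre \cite{P} is accumulated over many scales. We detect it by a factorization through $\ell^1$, an idea that we take from the proof of Peetre's theorem in \cite{PW}.

\begin{example}\label{ex}
There is a bounded domain $\Omega\subset\R^2$ with the measure density condition for which the space $Y=W^{1,1}(\R^2)|_\Omega$, with the quotient norm, has no bounded linear extension operator into $W^{1,1}(\R^2)$.

\emph{The domain.}
The intervals removed in the construction of the middle-thirds Cantor set have lengths $3^{-j}$. Let $O$ be the union of those with $j$ odd. Call those with $j$ even \emph{gaps}, and write them as $G=(a_G,b_G)$. With coordinates $(t,y)$, let
\[
\Omega=\big((0,1)\times(-1,0)\big)\cup\big(O\times(-1,1)\big).
\]
An interval of radius $r\le1$ centred in the Cantor set contains a component of $O$ of length at least $cr$. This gives the measure density condition. It also shows, by absolute continuity on lines, that for $v\in W^{1,1}(\R^2)$ the function
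\[
J_Gv=v(b_G,\cdot)-v(a_G,\cdot)\in L^1(0,1)
\]
depends only on $v|_\Omega$. So $J_G$ is defined on $Y$.

For $g\in C_c^\infty(0,1)$ let $u_G(g)$ be the restriction of $g(y)\chi_{\{t>a_G\}}$ to $\Omega$. To extend it, replace the jump by a steep transition inside $G$, next to $a_G$, and cut off for $1\le t\le2$. This shows that $J_Gu_G(g)=g$, that $J_{G'}u_G(g)=0$ for $G'\neq G$, and that finite sums satisfy
\begin{equation}\label{eq:Y}
\Big\|\sum_iu_{G_i}(g_i)\Big\|_Y\le4\sum_i\|g_i\|_{L^1}+\Big\|\sum_ig_i'(y)\chi_{\{t>a_{G_i}\}}\Big\|_{L^1((0,2)\times(0,1))}.
\end{equation}

\emph{Factorization.}
Suppose that $T\colon Y\to W^{1,1}(\R^2)$ is a bounded linear extension operator. Let $v=Tu$, and apply Lemma \ref{lem:smoothing} in $A=G\times(0,1)$. Since $J_GZ_Av=0$, we have
\[
J_Gu=\int_G\partial_tS_Av\,dt=\sum_{Q\sim Q'}(v_Q-v_{Q'})\int_G\psi_{Q'}\partial_t\psi_Q\,dt.
\]
The last integrals have $L^1$-norm at most $C\ell(Q)$. Let $I_G$ be the set of these pairs $(Q,Q')$. Let $I$ be the disjoint union of all the $I_G$, and $I_{\le G}$ the union of those $I_{G'}$ with $a_{G'}\le a_G$. Write $\|z\|_{I'}$ for the $\ell^1$-norm over $I'\subset I$. By \eqref{eq:energy}, the coefficients $C\ell(Q)(v_Q-v_{Q'})$ define a bounded linear map $B\colon Y\to\ell^1(I)$. The formula above gives linear maps $H_G\colon\ell^1(I)\to L^1(0,1)$ with
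\[
H_GB=J_G,\qquad\|H_Gz\|_{L^1}\le\|z\|_{I_G}.
\]

\emph{Iterated limits.}
For each $G$ fix gaps $G(k)$ to the left of $G$ with $a_{G(k)}\to a_G$. Define linear maps $x_G^h\colon C_c^\infty(0,1)\to\ell^1(I)$ by
\[
x^0_G(g)=Bu_G(g),\qquad x^{h+1}_G(g)=\lim_kx^h_{G(k)}(g),
\]
where the limit is taken coordinatewise along a fixed free ultrafilter. By \eqref{eq:Y} the vectors are bounded, so the limits exist. By \eqref{eq:Y} and induction, $\|x_G^h(g)-x_G^0(g)\|_I\le8h\|B\|\,\|g\|_{L^1}$.

A bounded operator $L^1(0,1)\to\ell^1(I)$ is integration against functions $\kappa_\iota$, $\iota\in I$, with $\sum_\iota|\kappa_\iota|\in L^\infty$. Hence there is $\kappa\in L^1((0,1)^2)$, depending on $G$ and $h$, such that
\[
H_Gx_G^h(g)=g+\int_0^1\kappa(\cdot,s)g(s)\,ds.
\]
Let $g\ge0$. Split it into finitely many smooth functions $g_l\ge0$, each supported in an interval of length $\delta$. If $\delta$ is small, then
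\begin{equation}\label{eq:gain}
\sum_l\|H_Gx_G^h(g_l)\|_{L^1}\ge\|g\|_{L^1}-\|g\|_{L^\infty}\iint_{|y-s|\le\delta}|\kappa|\ge\tfrac12\|g\|_{L^1}.
\end{equation}

\emph{Accumulation.}
We claim that for all $h\ge0$, all gaps $G$ and all $0\le g\in C_c^\infty(0,1)$ there is a sequence of finite sums $u_j=\sum_iu_{G_{ij}}(g_{ij})$, with $g_{ij}\ge0$, $\sum_ig_{ij}=g$ and $a_{G_{ij}}\le a_G$, such that
\begin{enumerate}
\item[(a)] $\sum_ig_{ij}'\chi_{\{t>a_{G_{ij}}\}}\to g'\chi_{\{t>a_G\}}$ in $L^1((0,2)\times(0,1))$;
\item[(b)] $z_j:=Bu_j-x^h_G(g)\to0$ coordinatewise;
\item[(c)] $\liminf_j\|z_j\|_{I_{\le G}}\ge\frac h2\|g\|_{L^1}$.
\end{enumerate}
We use the elementary fact that, for $x\in\ell^1(I)$ and $z_j\to0$ coordinatewise,
\begin{equation}\label{eq:l1}
\|x+z_j\|_{I'}=\|x\|_{I'}+\|z_j\|_{I'}+o(1).
\end{equation}

For $h=0$ take $u_j=u_G(g)$. Assume the claim for $h$, and split $g=\sum_lg_l$ as in \eqref{eq:gain} for $h+1$. Fix $l$. Let $(u_{k,j})_j$ be the sequence for $h$, $G(k)$ and $g_l$, and put $z_{k,j}=Bu_{k,j}-x_G^{h+1}(g_l)$. Since $J_Gu_{k,j}=0$, we have $\|z_{k,j}\|_{I_G}\ge\|H_Gx_G^{h+1}(g_l)\|_{L^1}$. Using (c) and \eqref{eq:l1} on $I_{\le G(k)}$, which is disjoint from $I_G$, we get
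\[
\liminf_j\|z_{k,j}\|_{I_{\le G}}\ge\tfrac h2\|g_l\|_{L^1}+\|H_Gx_G^{h+1}(g_l)\|_{L^1}.
\]
As $j\to\infty$, the vector $z_{k,j}$ tends coordinatewise to $x^h_{G(k)}(g_l)-x_G^{h+1}(g_l)$. This in turn tends to $0$ along a subsequence of $k$. So a diagonal sequence satisfies (a) and (b) for $h+1$, $G$ and $g_l$, together with the last lower bound.

Now add these sequences over $l$. By \eqref{eq:l1}, after passing successively to subsequences, the norms add up to within $o(1)$. Then \eqref{eq:gain} gives (c) for $h+1$, and the claim is proved.

Finally, \eqref{eq:Y}, \eqref{eq:l1} and (a)--(c) give
\[
\tfrac h2\|g\|_{L^1}\le\liminf_j\|Bu_j\|_I\le\|B\|\big(4\|g\|_{L^1}+2\|g'\|_{L^1}\big)
\]
for every $h$. This is impossible for $g\neq0$, so $T$ does not exist.
\end{example}

\end{document}
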